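\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\pl}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sk}{sk}

\begin{document}

\begin{center}\Large Yudovich Solutions of the Ideal Incompressible MHD Equations in 2D\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For the ideal incompressible MHD equations in the plane, with initial vorticity and current in $L^1\cap L^\infty$, we prove local existence and uniqueness of a log-Lipschitz solution, provided that the vorticity and the current are H\"older continuous where the magnetic field is small. No regularity is required elsewhere, and the data may be large. In particular, vortex patches may cross the field lines, which removes the frozen-in constraint from Hmidi's existence and uniqueness theorem. The flow is bi-Lipschitz, and the solution is a vanishing dissipation limit. Two counterexamples show that the vorticity can become unbounded at once, and that the theorem is false without the condition near the zeros of the field. The proof rests on conormal estimates along the field lines.
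\end{abstract}

\section{Introduction}

This paper concerns the ideal incompressible MHD system
\begin{equation}\label{mhd}
\left\{\begin{array}{l}
\pl_t u+u\cdot\nabla u+\nabla q=B\cdot\nabla B,\\
\pl_t B+u\cdot\nabla B=B\cdot\nabla u,\\
\dv u=\dv B=0
\end{array}\right.
\end{equation}
in $\R^2$, for the velocity $u$, the magnetic field $B$ and the total pressure $q$. The vorticity and the current are $\omega=\curl u$ and $j=\curl B$. The initial data are taken in the Yudovich class:
\begin{equation}\label{data}
u_0=\nabla^\perp\triangle^{-1}\omega_0,\qquad B_0=\bar B+\nabla^\perp\triangle^{-1}j_0,\qquad \omega_0,\ j_0\in L^1\cap L^\infty ,
\end{equation}
where $\nabla^\perp=(-\pl_2,\pl_1)$ and $\bar B$ is a constant vector, possibly zero. Our only further assumption is that
\begin{equation}\label{H}
\omega_0,\ j_0\in C^\gamma(\{x:|B_0(x)|<\delta\})\quad\text{for some }\gamma,\delta>0 .
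\end{equation}
It is void when $\inf|B_0|>0$. Our aim is to solve \eqref{mhd} for such data, and to obtain the solution as the limit, when $\mu,\nu\to0$, of solutions of
\begin{equation}\label{vmhd}
\left\{\begin{array}{l}
\pl_t u+u\cdot\nabla u+\nabla q=B\cdot\nabla B+\mu\triangle u,\\
\pl_t B+u\cdot\nabla B=B\cdot\nabla u+\nu\triangle B,\qquad \dv u=\dv B=0 .
\end{array}\right.
\end{equation}

For the Euler equations, Yudovich \cite{Yu} proved that bounded vorticity gives a unique solution, whose velocity is log-Lipschitz. His theorem is the basis of the theory of discontinuous vorticities. Its counterpart for \eqref{mhd} is a problem raised by Hmidi \cite{Hm}, and the difficulty appears already for short times. The Els\"asser fields $z^\pm=u\pm B$ and their curls $\omega^\pm=\omega\pm j$ satisfy
\begin{equation}\label{els}
\pl_tz^\pm+z^\mp\cdot\nabla z^\pm+\nabla q=0,\qquad
\pl_t\omega^\pm+z^\mp\cdot\nabla\omega^\pm=-\sk(\nabla z^\pm\nabla z^\mp),
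\end{equation}
where $(\nabla v)_{ik}=\pl_kv_i$ and $\sk A=A_{21}-A_{12}$. The last term is quadratic in singular integrals of $\omega^\pm$, so direct estimates close neither in $L^\infty$ nor in $L^p$.

We recall the closest earlier results. Local well-posedness is classical in spaces contained in the Lipschitz class \cite{Sc,CKS}, down to $B^1_{\infty,1}$ \cite{MY,CF}. Hmidi \cite{Hm} adapted the patch theory of Chemin \cite{Ch} and Bertozzi--Constantin \cite{BeC}. He constructed a unique Lipschitz solution when $\omega_0$ is the indicator function of a $W^{2,\infty}$ domain and $j_0\in L^1\cap W^{1,p}$, $p>2$. In his theorem $B_0$ must be nonzero on the boundary of the patch and also \emph{tangent} to it. When $B_0$ is a nonzero constant, Giardi \cite{Gi}, building on Zhang \cite{Zh}, recently proved existence and uniqueness, with a bi-Lipschitz flow, for $u_0\in H^s(\R^2)$, $s>3/2$. These two papers use the Lagrangian wave equation and the null structure of Alfv\'en waves, which goes back to \cite{BSS}. The velocity of a patch is not in $H^{3/2}$, and the class \eqref{data} is not contained in $H^s_{loc}$ for any $s>1$. Thus even a circular patch in a uniform field is outside all these results. A Yudovich theory is available for a modified system with inertia of the charge carriers \cite{CH}.

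Conormal estimates appear in the work of Du and Luo \cite{DL} on a different question, the vanishing dissipation limit at a curved wall on which $B\cdot n=0$. Extending \cite{MR}, they measure regularity only along the wall. They recover the normal derivative from the current and a curvature-corrected vorticity, bound these in Els\"asser form, and use the induction equation to exchange an uncontrolled spatial derivative for a time derivative. Every field line is a curve on which $B\cdot n=0$, and, like them, we use Els\"asser variables and conormal norms, here taken along the field lines.

We introduce some notation. We write $[f]_{\gamma,U}$ for the H\"older seminorm on a set $U$, $D(x,\sigma)$ for an open disc, $\Q=\nabla\triangle^{-1}\dv$, $\mathbb P=I-\Q$, and
\[
\|f\|_{LL}=\|f\|_{L^\infty}+\sup_{0<|x-y|\le1/2}\frac{|f(x)-f(y)|}{|x-y|\log(1/|x-y|)} .
\]
The flows of $u$, $z^\pm$ and $B_0$ are denoted by $X_t$, $Y^\pm_t$ and $\Phi_s$. For a set $U$ containing the zeros of $B_0$, to be fixed in Section 3, the conormal space $C^\gamma_{co}$ consists of the continuous functions with finite norm
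\begin{equation}\label{co}
\|f\|_{co}=\|f\|_{L^\infty}+\sup_{h\ne0}|h|^{-\gamma}\|f\circ\Phi_h-f\|_{L^\infty}+[f]_{\gamma,U}.
\end{equation}
A \emph{solution} of \eqref{mhd} on $[0,T]$ is a pair of bounded divergence-free fields with $\nabla u,\nabla B\in L^\infty(0,T;L^2)$ and
\begin{equation}\label{sol}
z^\pm(t)=z_0^\pm-\int_0^t\mathbb P(z^\mp\cdot\nabla z^\pm)\,d\tau .
\end{equation}
This is \eqref{mhd} with $\nabla q=-\Q(z^-\cdot\nabla z^+)$.

The first theorem is the existence and uniqueness result.

\begin{thm}\label{thm1}
Assume \eqref{data} and \eqref{H}. There is $T>0$ such that \eqref{mhd} has exactly one solution on $[0,T]$ with data $(u_0,B_0)$. For $0\le t\le T$ and $2\le p<\infty$ it satisfies
\begin{equation}\label{main}
\|(u,B)(t)\|_{LL}+\|\nabla X_t\|_{L^\infty}+\|\nabla Y_t^\pm\|_{L^\infty}\le C,\qquad
\|\nabla(u,B)(t)\|_{L^p}\le C_p .
\end{equation}
The time and the constants depend on the data only through $\gamma$, $\delta$, $|\bar B|$ and the norms in \eqref{data} and \eqref{H}.
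\end{thm}

For example, let $\omega_0=c_1\mathbf 1_{D_1}$ and $j_0=c_2\mathbf 1_{D_2}+\tilde\jmath$, where $D_1,D_2$ are any bounded measurable sets and $\tilde\jmath\in L^1\cap C^\gamma$. Then \eqref{H} holds as soon as $B_0\ne0$ on $\pl D_1\cup\pl D_2$. This includes Hmidi's patches described above, and requires neither tangency nor regularity of the boundary. The flows preserve area, so \eqref{main} makes them bi-Lipschitz, which is false in general for Yudovich solutions of the Euler equations \cite{BC}.

With \eqref{main} one can pass to the limit in \eqref{vmhd}.

\begin{thm}\label{thm2}
Let $(u,B)$ be the solution in Theorem \ref{thm1}, let $0<\mu,\nu\le1/2$ and $\kappa=\min(\mu,\nu)$. Let $(u^{\mu,\nu},B^{\mu,\nu})$ be a weak solution of \eqref{vmhd} with the same data and with $(u^{\mu,\nu}-u_0,B^{\mu,\nu}-B_0)\in C([0,T];L^2)\cap L^2(0,T;H^1)$. Then
\begin{equation}\label{rate}
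\|(u^{\mu,\nu}-u,B^{\mu,\nu}-B)(t)\|_{L^2}^2\le Ct(\mu+\nu)\kappa^{-Ct},\qquad 0\le t\le T,
\end{equation}
with $C$ independent of $\mu,\nu$. In particular, if $\mu,\nu\to0$ with $\kappa\ge(\mu+\nu)^m$ for a fixed $m$, the left side tends to zero uniformly for $t\le\min(T,1/(2Cm))$.
\end{thm}

For data of finite energy, the viscous solution here is the usual global one \cite{ST}. The last theorem shows the limits of a Yudovich theory for \eqref{mhd}.

\begin{thm}\label{thm3}
{\rm(i)} There are data \eqref{data} with $|B_0|\ge1/2$ for which the solution in Theorem \ref{thm1} has $\omega(t)\notin L^\infty$ and $j(t)\notin L^\infty$ for every small $t>0$.

{\rm(ii)} There are data \eqref{data} for which \eqref{mhd} has no solution with $\sup_{t\le T}\|(u,B)(t)\|_{LL}<\infty$, for any $T>0$.
\end{thm}

Thus $LL$ cannot be replaced by the Lipschitz class in Theorem \ref{thm1}, and \eqref{H} cannot be omitted. Some data violating \eqref{H} do have log-Lipschitz solutions, for instance those with $B_0=0$. We do not decide whether all data \eqref{data} have solutions of lower regularity.

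Theorem \ref{thm1} rests on the a priori estimates of Section 3, which have three steps. First, on each moving field line write $B=b(\cos\theta,\sin\theta)$. The transversal derivative of the flow is determined by one scalar $\phi$, which satisfies
\[
b\phi_t-\phi b_t=2\theta_t-\omega,\qquad b\phi_s-\phi b_s=2\theta_s-j .
\]
Here $\theta_s$ is $b$ times the curvature of the line, so the right sides are the analogues of the corrected vorticity of \cite{MR,DL}. These identities give a wave equation for $\phi$ on that line alone. Its coefficients are derivatives of H\"older functions, and we treat them by Young integration in null coordinates, in the spirit of \cite{KT,QT}. The outcome is
\[
\|\nabla Y^\pm\|_{C^{5/8}([0,T];C^\gamma_{co})}\le C,
\]
with no Lipschitz bound on $u$ or $B$. Second, since $5/8>1/2$, the linear problem $\pl_tv+z^\mp\cdot\nabla v+\nabla\pi=0$, $\dv v=0$ becomes a Young differential equation driven by $\nabla Y^\mp$. We estimate it in $L^p$ and in $C^\gamma_{co}$. Third, following an idea of Vishik \cite{Vi}, we evolve each dyadic block of $z_0^\pm$ separately. Interpolation along the field lines gives, away from the zeros of $B$,
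\[
|v_k|\le C2^{-(1-\gamma)k},\qquad |\nabla v_k|\le C
\]
for the $k$th piece, and summation gives the log-Lipschitz bound. The mechanism in Theorem \ref{thm3}(i) is that of Elgindi--Masmoudi \cite{EM}, and (ii) uses the hyperbolic flow of Bahouri--Chemin \cite{BC}.

\section{Preliminaries}

Throughout, $\beta=3/4$ and $\rho=5/8$. We may decrease $\gamma$ in \eqref{H}, so we assume $0<\gamma\le1/8$. The inhomogeneous Littlewood--Paley blocks \cite{BCD} are $\Delta_k$, $k\ge-1$, and $S_m=\sum_{k\le m}\Delta_k$.

\subsection{Young type inequalities}

\begin{prop}\label{young}
Let $1/2<\alpha<1$ and $I=[t_0,t_1]$, and let $E,E_1$ be Banach spaces. If $g\in C^\alpha(I;E_1)$ and $f\in C^\alpha(I;\mathcal L(E_1,E))$, then the Riemann--Stieltjes integral exists and
\[
\Big\|\int_If\,dg\Big\|\le C_\alpha|I|^\alpha[g]_\alpha\big(\|f(t_0)\|+|I|^\alpha[f]_\alpha\big).
\]
\end{prop}

This is Young's inequality \cite{Yo}; see also \cite[Chapter 4]{FH}.

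\begin{prop}\label{ode}
Let $T\le1$, and let $y\in C^\rho([0,T];E)$ satisfy $y(t)=y(0)+\int_0^t(Ay+f)\,dg$. Here $g$, $f$, $A$ are $C^\rho$ functions of time with values in $E_1$, $\mathcal L(E_1,E)$, $\mathcal L(E,\mathcal L(E_1,E))$. If $\|A\|_{C^\rho}+[g]_\rho\le K$, then
\[
\|y\|_{C^\rho}\le C(K)\big(\|y(0)\|+\|f\|_{C^\rho}\big).
\]
\end{prop}

\begin{proof}
On $I=[t_0,t_0+h]$, Proposition \ref{young} gives $[y]_{\rho,I}\le C(K)(\|y(t_0)\|+h^\rho[y]_{\rho,I}+\|f\|_{C^\rho})$. Absorb the middle term by taking $h=h(K)$ small, and iterate.
\end{proof}

\subsection{Product estimate in null coordinates}

Let $0<4T\le s_0\le1/2$, $\xi=s+t$, $\eta=s-t$ and
\[
\D=\{0\le t\le T,\ |s|+t\le s_0\}=\{-s_0\le\eta\le\xi\le s_0,\ \xi-\eta\le2T\}.
\]
A rectangle will mean a product of intervals in the variables $(\xi,\eta)$ contained in $\D$. Its sides are at most $2T$. For smooth $f$ put
\[
[f]_\Box=\sup_R|R|^{-\beta}\Big|\iint_Rf_{\xi\eta}\,d\xi d\eta\Big|,\qquad \|f\|_*=\|f\|_{C^\beta(\D)}+[f]_\Box ,
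\]
where $R$ runs over rectangles. The integral is the alternating sum of the four corner values of $f$. Hence $\|fg\|_*\le C\|f\|_*\|g\|_*$. If $f$ takes values in a convex set on which $\Theta$ is $C^2$, then
\begin{equation}\label{comp}
[\Theta(f)]_\Box\le C\big(\|\Theta'\|_{L^\infty}[f]_\Box+\|\Theta''\|_{L^\infty}[f]_\beta^2\big),
\end{equation}
as one sees by replacing $f$ on $R$ by the bilinear interpolant of its corner values. Let $\mathcal T(\xi,\eta)=\{(\xi',\eta'):\eta\le\eta'\le\xi'\le\xi\}$ and
\[
\mathcal I(f,g)(\xi,\eta)=\iint_{\mathcal T(\xi,\eta)}f\,g_{\xi\eta}.
\]
Then $\mathcal I_{\xi\eta}=-fg_{\xi\eta}$, and $\mathcal I$ has zero Cauchy data at $t=0$.

\begin{prop}\label{null}
For smooth $f,g$, let $K=\|g\|_*(\|f\|_{L^\infty}+T^\beta\|f\|_*)$. Then
\[
[\mathcal I(f,g)]_\Box\le CK,\qquad \|\mathcal I(f,g)\|_{C^\beta(\D)}\le CT^\beta K,
\]
with an absolute constant $C$.
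\end{prop}

\begin{proof}
Let $R=I_1\times I_2$. By Proposition \ref{young}, $f(\xi,\cdot)$ defines a functional $\psi\mapsto\int_{I_2}f(\xi,\cdot)\,d\psi$ on $C^\beta(I_2)$ modulo constants. Its norm is at most $C|I_2|^\beta(\|f\|_{L^\infty}+T^\beta\|f\|_*)$, and its $C^\beta$ seminorm in $\xi$ is at most $C|I_2|^\beta\|f\|_*$. The map $\xi\mapsto g(\xi,\cdot)$ into this quotient space has $C^\beta$ seminorm at most $[g]_\Box$. A second use of Proposition \ref{young} gives
\[
\Big|\iint_Rfg_{\xi\eta}\Big|\le CK|R|^\beta ,
\]
which is the first assertion.

A triangle $\mathcal T$ with legs $h$ is, up to a null set, a disjoint union of $2^{i-1}$ squares of side $2^{-i}h$, $i\ge1$. Since $2\beta>1$, the integral over it is at most $CKh^{2\beta}$. In particular $|\mathcal I|\le CKT^{2\beta}$. If $P,P'\in\D$ are at distance $h$, then $\mathcal T(P)\setminus\mathcal T(P')$ consists of at most two rectangles with one side at most $h$, and at most two such triangles with legs at most $\min(h,2T)$. So $|\mathcal I(P)-\mathcal I(P')|\le CKT^\beta h^\beta$.
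\end{proof}

\subsection{Hodge type estimates}

For $g\in L^4$ let $H=\nabla^2\triangle^{-1}g$. If $v$ is divergence free with $\curl v=g$ and $\nabla v\in L^4$, then $\nabla v=JH$, where $Jx=x^\perp=(-x_2,x_1)$. The interior Schauder estimate \cite[Chapter 4]{GT} gives, for $0<\sigma\le1$ and $p\ge2$,
\begin{equation}\label{schauder}
\|H\|_{L^\infty(D(x,\sigma/2))}+\sigma^\gamma[H]_{\gamma,D(x,\sigma/2)}\le C\big(\|g\|_{C^\gamma(D(x,\sigma))}+\sigma^{-2/p}\|H\|_{L^p}\big).
\end{equation}
The next estimate is of the type found in \cite{Ch,BeC,Do}. We prove the form that we need.

\begin{prop}\label{hodge}
Let $B$ be a smooth divergence-free field with $\|B\|_{C^\beta}\le K$ and flow $\Psi_h$. Let $g$ be continuous, with $\|g\|_{L^4}+\|g\|_{L^\infty}\le1$ and $\|g\circ\Psi_h-g\|_{L^\infty}\le|h|^\gamma$ for all $h$. Then $\|HB\|_{C^\gamma(\R^2)}\le C(K,\gamma)$.
\end{prop}

\begin{proof}
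With $R_{ik}=\pl_i\pl_k\triangle^{-1}$ we have $(HB)_i=(\Q(gB))_i+\sum_k[B_k,R_{ik}]g$.

Let $g_\epsilon=\epsilon^{-1}\int_0^\epsilon g\circ\Psi_h\,dh$. Then $|g-g_\epsilon|\le\epsilon^\gamma$, and $\dv(g_\epsilon B)=\epsilon^{-1}(g\circ\Psi_\epsilon-g)$ is bounded by $\epsilon^{\gamma-1}$. For $m\ge0$ and $\epsilon=2^{-m}$ this gives
\[
\|\Delta_m\Q(gB)\|_{L^\infty}\le C(2^{-m}\epsilon^{\gamma-1}+\epsilon^\gamma)\le C2^{-m\gamma}.
\]
The block $m=-1$ is bounded by $C\|gB\|_{L^4}$. So $\Q(gB)$ is bounded in $C^\gamma$.

The commutator has a kernel $\mathcal K(x,y)$ bounded by $C|x-y|^{-2}\min(1,|x-y|^\beta)$, so it maps $L^4\cap L^\infty$ to $L^\infty$. Let $\epsilon=|x-x'|\le1/4$. The disc $|y-x|\le2\epsilon$ contributes at most $C\epsilon^\beta$ at both $x$ and $x'$. Outside this disc,
\[
|\mathcal K(x,y)-\mathcal K(x',y)|\le C\epsilon^\beta|x-y|^{-2}+C\epsilon|x-y|^{\beta-3}\le C\epsilon^\beta|x-y|^{-2}.
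\]
The integral of this against $|g|$ is at most $C\epsilon^\beta\log(1/\epsilon)\le C\epsilon^\gamma$.
\end{proof}

Where $B\ne0$, a symmetric matrix $H$ is determined by its trace $g$ and by $HB$. With $n=B^\perp/|B|$,
\begin{equation}\label{alg}
H=g\,n\otimes n+L_B(HB),\qquad L_B(w)=|B|^{-2}\big(B\otimes w+w\otimes B-(B\cdot w)I\big).
\end{equation}
Indeed, both sides are symmetric, have the same trace and agree on $B$.

\subsection{Smooth solutions}

A solution is called smooth if $z^\pm\mp\bar B\in C([0,T];H^m)$ for all $m$.

\begin{prop}\label{cont}
Divergence-free data with $z_0^\pm\mp\bar B\in H^\infty$ have a smooth solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\sup_{t<T^*}\|(u,B)(t)\|_{LL}=\infty$.
\end{prop}

This is the classical energy method \cite{Sc,CKS}. It gives $\frac{d}{dt}\|(u,B-\bar B)\|_{H^m}\le C_m\|\nabla(u,B)\|_{L^\infty}\|(u,B-\bar B)\|_{H^m}$. The criterion follows from $\|\nabla f\|_{L^\infty}\le C(1+\|f\|_{LL})\log(e+\|f\|_{H^3})$.

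\section{A priori Estimates}

Let $d:\R^2\to\R$ be $1$-Lipschitz. It will measure the distance from the set where the data are rough. Put $U_t=\{d>\sqrt t\}$ and
\[
M(t)=\sup_{0\le\tau\le t}\sum_\pm\Big\{\|z^\pm(\tau)\mp\bar B\|_{L^4}+\|\omega^\pm(\tau)\|_{L^2}+\|\omega^\pm(\tau)\|_{L^{16}}+\|\omega^\pm(\tau)\|_{C^\gamma(U_\tau)}\Big\}.
\]
Norms over the empty set are zero.

\begin{thm}\label{apriori}
Let $0<r\le1/10$ and $M_0\ge1$. There is $T_*=T_*(\gamma,r,M_0)>0$ with the following property. If a smooth solution on $[0,T]$, $T\le T_*$, satisfies
\begin{equation}\label{hyp}
|\bar B|+M(0)+\sum_\pm\|\omega_0^\pm\|_{L^\infty}\le M_0,\qquad |B_0|\ge2r\ \text{ on }\{d\le4r\},
\end{equation}
then $M(T)\le3M_0$, and \eqref{main} holds with constants depending only on $\gamma,r,M_0$ and, for $C_p$, on $p$.
\end{thm}

The sets $U_t$ decrease and the solution is smooth, so $M$ is continuous. It therefore suffices to prove the theorem under the additional assumption
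\begin{equation}\label{boot}
M(T)\le4M_0 .
\end{equation}
In this section $C$ and $c$ depend only on $\gamma,r,M_0$, and $T_*\le1$ is decreased finitely many times in terms of the same quantities. In \eqref{co} we take $U=\{d\ge2r\}$. Then $C^\gamma_{co}$ is a Banach algebra and $\|f\|_{co}\le C\|f\|_{C^\gamma}$.

The induction equation says that $B(t,X_t)=\nabla X_t\,B_0$. Hence, if $\Psi_h$ is the flow of $B(t)$ at a fixed time $t$,
\begin{equation}\label{commute}
Y_t^\pm=X_t\circ\Phi_{\pm t},\qquad Y_t^\pm\circ\Phi_h=\Psi_h\circ Y_t^\pm .
\end{equation}
We write $F^\pm=\nabla Y^\pm$. Then $F^\pm B_0=B\circ Y^\pm$. Since $\det F^\pm=1$, the inverse of $F^\pm$ depends linearly on $F^\pm$.

\subsection{Pressure estimates}

\begin{lem}\label{press}
For $t\le T$,\quad $\|\nabla z^\pm\|_{L^{16}}+\|z^\pm\|_{C^{7/8}}+\|\nabla q\|_{C^\beta}\le C$.
\end{lem}

\begin{proof}
The bounds on $z^\pm$ follow from \eqref{boot}, the Calder\'on--Zygmund inequality and Morrey's inequality. The fields $\nabla q=-\Q(z^-\cdot\nabla z^+)$ and $\nabla^2q=-\nabla^2\triangle^{-1}\mathrm{tr}(\nabla z^+\nabla z^-)$ are then bounded in $L^8$, and $W^{1,8}\subset C^{3/4}$.
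\end{proof}

We may therefore assume that $X_t$ and $Y_t^\pm$ move each point by at most $r$, and that $\sqrt T\le r/2$.

\subsection{Estimates away from the rough set}

\begin{lem}\label{reg}
For $t\le T$,
\begin{gather}
\|\omega^\pm(t)\|_{C^\gamma(U_t)}\le2\|\omega_0^\pm\|_{C^\gamma(U_0)}+CT^{5/8},\label{reg1}\\
\|\nabla z^\pm(t)\|_{C^\gamma(\{d\ge r\})}+\|\nabla X_t\|_{L^\infty(U)}+\|(F^\pm,\pl_tF^\pm)(t)\|_{C^\gamma(U)}\le C.\label{reg2}
\end{gather}
\end{lem}

\begin{proof}
Let $0<\sigma\le1$ and $x,x'\in\{d\ge\sqrt\tau+\sigma\}$. Then $D(x,\sigma)\subset U_\tau$. For $z=z^\pm(\tau)$, \eqref{schauder} with $p=16$ gives
\begin{equation}\label{loc}
|\nabla z(x)|+\frac{|z(x)-z(x')|}{|x-x'|}\le C\sigma^{-1/8},\qquad
\frac{|\nabla z(x)-\nabla z(x')|}{|x-x'|^\gamma}\le C\sigma^{-1/4}.
\end{equation}
When $|x-x'|\ge\sigma/2$, the two quotients are estimated by the $C^{7/8}$ bound on $z$ and by the pointwise bound on $\nabla z$, respectively.

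Let $x(\tau)$, $x'(\tau)$ be trajectories of $z^\mp$ that lie in $U_t$ at time $t$. For $\tau\le t$ we have $\sqrt t-\sqrt\tau\ge(t-\tau)/(2\sqrt T)$. So, for small $T_*$,
\[
d(x(\tau))>\sqrt t-C(t-\tau)\ge\sqrt\tau+(t-\tau),
\]
and likewise for $x'$. Thus \eqref{loc} applies with $\sigma=t-\tau$. Gronwall's inequality gives $|x(\tau)-x'(\tau)|\le2|x(t)-x'(t)|$. The right side of the equation for $\omega^\pm$ in \eqref{els} has $C^\gamma$ norm at most $C(t-\tau)^{-3/8}$ on $\{d\ge\sqrt\tau+t-\tau\}$. Integration along the two trajectories proves \eqref{reg1}.

Taking $\sigma=r/2$, we see that \eqref{loc} holds on $\{d\ge r\}$ with right sides $C$. Trajectories starting in $U$ stay in this set. Now \eqref{reg2} follows from $\pl_tF^\pm=(\nabla z^\pm\circ Y^\pm)F^\pm$, the same equation for $\nabla X$, and Gronwall's inequality.
\end{proof}

\subsection{Normal derivative estimates}

Fix a point $a$ with $d(a)\le4r$, and set
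\[
\Gamma(t,s)=X_t(\Phi_s(a)),\qquad G(t,s)=\nabla(X_t\circ\Phi_s)(a).
\]
For each $t$, the curve $\Gamma(t,\cdot)$ is a field line.

\begin{lem}\label{normal}
There is $s_0=s_0(\gamma,r,M_0)\in(0,1/2]$, with $s_0\|B_0\|_{L^\infty}\le r$, such that
\[
|B(t,\Gamma(t,s))|\ge r\ \text{ on }\D,\qquad \|G\|_{C^\beta(\D)}\le C .
\]
\end{lem}

\begin{proof}
In this proof all fields are evaluated at $(t,\Gamma(t,s))$ and regarded as functions of $(t,s)\in[0,T]\times\R$. We have $\Gamma_t=u$ and $\Gamma_s=B$. Equations \eqref{mhd}, \eqref{els} and the curl of the momentum equation give
\begin{equation}\label{sheet}
B_t=u_s,\qquad (\pl_t\mp\pl_s)z^\pm=-\nabla q,\qquad B_{tt}-B_{ss}=-\pl_s(\nabla q),\qquad \omega_t=j_s .
\end{equation}

\emph{The coefficients.} By Lemma \ref{press}, $z^\pm$ and $\nabla q$ are bounded in $C^\beta$ as functions of $s$. By the second identity in \eqref{sheet}, $u$ and $B$ are then bounded in $C^\beta([0,T]\times\R)$. Choose $s_0$ so small that $|B-B_0(a)|\le r$ on $\D$, and let $4T_*\le s_0$. By \eqref{hyp}, $B$ takes its values on $\D$ in a disc on which $|B|\ge r$.

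Let $R$ be a rectangle with sides $h_1\le h_2\le1$. Its sections at fixed $t$ have length at most $h_1$, and $t$ ranges over an interval of length at most $h_2$. Since $\pl_t^2-\pl_s^2=-4\pl_\xi\pl_\eta$, integrating the third identity in \eqref{sheet} first in $s$ gives
\[
\Big|\iint_RB_{\xi\eta}\Big|\le Ch_2h_1^\beta\le C|R|^\beta .
\]
Thus $\|B\|_*\le C$. Write $B=be$, with $b=|B|$, $e=(\cos\theta,\sin\theta)$ and $n=e^\perp$. By \eqref{comp},
\begin{equation}\label{coef}
\|(b,1/b,\theta,e,n)\|_*\le C .
\end{equation}

\emph{The equation.} We have $G_t=\nabla u\,G$, $G_s=\nabla B\,G$, $\det G=1$ and $GB_0(a)=B$. Let $W=GB_0(a)^\perp/|B_0(a)|^2$. Then $B^\perp\cdot W=1$, so
\[
W=\phi e+n/b,\qquad \phi(0,0)=0 .
\]
It suffices to bound $\phi$ in $C^\beta(\D)$. Both $B$ and $W$ solve $w_t=\nabla u\,w$, so
\[
B\cdot W_t-W\cdot B_t=B\cdot(\nabla u-\nabla u^T)W=\omega\,B\cdot W^\perp=-\omega .
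\]
On the other hand $B\cdot W_t=b\phi_t-\theta_t$ and $W\cdot B_t=\phi b_t+\theta_t$. The same computation applies in $s$. Hence
\begin{equation}\label{corr}
b\phi_t-\phi b_t=2\theta_t-\omega,\qquad b\phi_s-\phi b_s=2\theta_s-j .
\end{equation}
Differentiate the first identity in $t$ and the second in $s$, and use $\omega_t=j_s$. This gives
\[
\phi_{\xi\eta}=(\phi/b)\,b_{\xi\eta}+(2/b)\,\theta_{\xi\eta}.
\]
Therefore
\begin{equation}\label{duh}
\phi=\phi_L-\mathcal I(\phi/b,b)-\mathcal I(2/b,\theta),\qquad
\phi_L=\frac{\phi(0,\xi)+\phi(0,\eta)}2+\frac12\int_\eta^\xi\phi_t(0,s)\,ds .
\end{equation}

\emph{The Cauchy data.} We exchange time derivatives for derivatives along the line by means of $B_t=u_s$, that is, $b_t=e\cdot u_s$ and $b\theta_t=n\cdot u_s$. At $t=0$, \eqref{corr} becomes
\[
\Big(\frac\phi b\Big)_s=\frac{2\theta_s-j_0}{b^2},\qquad
\phi_t=\Big(\frac{\phi e}b+\frac{2n}{b^2}\Big)\cdot u_s-\frac{\omega_0}b .
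\]
Recall that $\omega_0$ and $j_0$ are bounded. Proposition \ref{young} and the first identity bound $\phi(0,\cdot)$ in $C^\beta$. Proposition \ref{young} and the second identity then bound the primitive of $\phi_t(0,\cdot)$ in $C^\beta$. So $\|\phi_L\|_{C^\beta}\le C$, and clearly $[\phi_L]_\Box=0$.

\emph{Conclusion.} By \eqref{coef}, \eqref{duh} and Proposition \ref{null},
\[
\|\phi\|_{C^\beta}\le C+CT^\beta\|\phi\|_*,\qquad [\phi]_\Box\le C\big(1+\|\phi\|_{L^\infty}+T^\beta\|\phi\|_*\big).
\]
Inserting the first inequality into the second gives $\|\phi\|_*\le C+CT^\beta\|\phi\|_*$. The norm is finite because the solution is smooth. Hence $\|\phi\|_*\le C$ for small $T_*$.
\end{proof}

In particular, by \eqref{commute},
\begin{equation}\label{lower}
|B(t,Y_t^\pm(a))|\ge r\qquad\text{if }d(a)\le4r .
\end{equation}

\begin{lem}\label{flow}
We have $\sup_{t\le T}\|\nabla X_t\|_{L^\infty}+\|F^\pm\|_{C^\rho([0,T];C^\gamma_{co})}\le C$.
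\end{lem}

\begin{proof}
In \eqref{co} it is enough to consider $|h|\le s_0/2$. If $d(a)\le3r$, then $\nabla X_t(a)=G(t,0)$, and \eqref{commute} gives
\[
F^\pm(t,\Phi_h(a))=G(t,h\pm t)\,G(0,h)^{-1}.
\]
This is bounded in $C^\beta$ as a function of $(t,h)$. Its double difference between the times $t,t'$ and the parameters $h,0$ is thus at most $C\min(|t-t'|,|h|)^\beta\le C|t-t'|^\rho|h|^\gamma$. If $d(a)\ge3r$, then $\Phi_h(a)\in U$, and the same bounds follow from \eqref{reg2}. That estimate also controls the last term in \eqref{co}.
\end{proof}

\subsection{Conormal estimates}

Fix a sign and write $z=z^\mp$, $Y=Y^\mp$, $F=F^\mp$. Let $E$ be either $L^p$, $2\le p<\infty$, or $E_{co}=C^\gamma_{co}\cap L^4$. In the first case constants may depend on $p$. Multiplication maps $C^\gamma_{co}\times E$ boundedly to $E$. Set
\[
\Q_tf=\big(\Q(f\circ Y_t^{-1})\big)\circ Y_t,\qquad \mathcal R_tf=\big(\nabla^2\triangle^{-1}(f\circ Y_t^{-1})\big)\circ Y_t .
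\]
These two operators have the same entries.

\begin{lem}\label{riesz}
The maps $t\mapsto\Q_t$ and $t\mapsto\mathcal R_t$ are bounded by $C$ in $C^\rho([0,T];\mathcal L(E))$.
\end{lem}

\begin{proof}
We first fix $t$. The bound in $L^p$ is clear, since $Y_t$ preserves area. Let $\|f\|_{E_{co}}\le1$ and $g=f\circ Y_t^{-1}$. We claim that, for $|a-a'|\le c$,
\begin{equation}\label{pt}
|\mathcal R_tf(a)|\le C,\qquad |\mathcal R_tf(a)-\mathcal R_tf(a')|\le|f(a)-f(a')|+C|a-a'|^\gamma .
\end{equation}
By Lemma \ref{flow}, $Y_t$ is uniformly bi-Lipschitz. By \eqref{commute}, Proposition \ref{hodge} applies to $g$ and $B(t)$. If $d(a)\le3r$, then \eqref{lower} holds at $a$ and $a'$, and \eqref{pt} follows from \eqref{alg}. If $d(a)\ge3r$, then $D(a,r)\subset U$. So $g$ is bounded in $C^\gamma$ on a disc of fixed radius about $Y_t(a)$, and \eqref{pt} follows from \eqref{schauder} with $p=4$. Since $|\Phi_h(a)-a|\le C|h|$, \eqref{pt} gives $\|\mathcal R_tf\|_{co}\le C$.

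Now let $f\in E$ be a vector field, $w=\Q_tf$ and $A=F(t)F(t')^{-1}$. The field $w\circ Y_t^{-1}$ is curl free and $(f-w)\circ Y_t^{-1}$ is divergence free. Pull them back by the area-preserving map $Y_t\circ Y_{t'}^{-1}$, the first as a one-form and the second as a vector field. We obtain
\[
\Q_{t'}(A^Tw)=A^Tw,\qquad \Q_{t'}(A^{-1}(f-w))=0 .
\]
Consequently
\[
\Q_tf-\Q_{t'}f=(I-\Q_{t'})\big((I-A^T)w\big)-\Q_{t'}\big((I-A^{-1})(f-w)\big).
\]
By Lemma \ref{flow}, $\|I-A\|_{co}+\|I-A^{-1}\|_{co}\le C|t-t'|^\rho$, and the lemma follows.
\end{proof}

Consider the linear problem
\begin{equation}\label{lin}
\pl_tv+\mathbb P(z\cdot\nabla v)=0,\qquad v(0)=v_0\in H^\infty,\quad \dv v_0=0 .
\end{equation}
Since $z$ is smooth, the energy method gives a unique smooth solution, depending continuously on $v_0$ in each $H^m$. Put $V=v\circ Y$, $\Omega=(\curl v)\circ Y$ and $Z=(\nabla v)\circ Y=J\mathcal R_t\Omega$.

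\begin{lem}\label{linear}
We have
\[
\|V\|_{C^\rho([0,T];E)}\le C\|v_0\|_E,\qquad \|(\Omega,Z)\|_{C^\rho([0,T];E)}\le C\|\curl v_0\|_E .
\]
\end{lem}

\begin{proof}
The field $z\cdot\nabla v-v\cdot\nabla z$ is divergence free, so $(\pl_t+z\cdot\nabla)v=\Q(v\cdot\nabla z)$. Also $(\pl_t+z\cdot\nabla)\curl v=-\sk(\nabla v\nabla z)$. We have no pointwise bound on $\nabla z$, but $(\nabla z)\circ Y=\pl_tF\,F^{-1}$. Hence
\begin{equation}\label{yde}
dV=\Q_t\big(dF\,F^{-1}V\big),\qquad d\Omega=-\sk\big(Z\,dF\,F^{-1}\big),\qquad Z=J\mathcal R_t\Omega .
\end{equation}
By smoothness, $V$ and $\Omega$ belong to $C^\rho([0,T];E)$. By Lemmas \ref{flow} and \ref{riesz}, Proposition \ref{ode} applies to each equation, with $g=F$, $E_1=C^\gamma_{co}$ and $f=0$.
\end{proof}

The field $z^\pm\mp\bar B$ solves \eqref{lin}. Lemma \ref{linear} with $E=L^p$ therefore gives
\begin{equation}\label{lp}
\|z^\pm(t)\mp\bar B\|_{L^4}\le(1+CT^\rho)\|z_0^\pm\mp\bar B\|_{L^4},\qquad
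\|\omega^\pm(t)\|_{L^p}\le(1+C_pT^\rho)\|\omega_0^\pm\|_{L^p}.
\end{equation}

\subsection{$L^\infty$ estimates}

Let $v_k$ solve \eqref{lin} with data $\Delta_k(z_0^\pm\mp\bar B)$, $k\ge-1$, and define $V_k,\Omega_k,Z_k$ as above. By linearity, $z^\pm\mp\bar B=\sum_kv_k$.

\begin{lem}\label{block}
Uniformly in $k$,
\[
\|v_k(t)\|_{L^\infty}\le C2^{-(1-\gamma)k},\qquad \|Z_k(\cdot,a)\|_{C^\rho([0,T])}\le C\quad\text{if }d(a)\le4r .
\]
\end{lem}

\begin{proof}
By \eqref{hyp} and Bernstein's inequalities, $v_k(0)$ and $\curl v_k(0)$ have norms in $C^\gamma\cap L^4$ at most $C2^{-(1-\gamma)k}$ and $C2^{\gamma k}$, respectively. Let
\[
P_k=B_0\cdot\nabla V_k=Z_kFB_0=(B\cdot\nabla v_k)\circ Y .
\]
Lemmas \ref{flow} and \ref{linear} give
\begin{equation}\label{two}
\|V_k\|_{C^\rho([0,T];C^\gamma_{co})}\le C2^{-(1-\gamma)k},\qquad \|P_k\|_{C^\rho([0,T];C^\gamma_{co})}\le C2^{\gamma k}.
\end{equation}
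This contains the first assertion. The identity $f\circ\Phi_h-f=\int_0^h(B_0\cdot\nabla f)\circ\Phi_s\,ds$ implies, for $h>0$,
\[
\|B_0\cdot\nabla f\|_{L^\infty}\le h^{\gamma-1}\|f\|_{co}+h^\gamma\|B_0\cdot\nabla f\|_{co}.
\]
Apply this with $h=2^{-k}$ to $V_k(t)$ and to $V_k(t)-V_k(t')$. The powers of $2^k$ in \eqref{two} cancel, and
\begin{equation}\label{tang}
\|P_k\|_{C^\rho([0,T];L^\infty)}\le C .
\end{equation}

It remains to bound the normal derivative. Fix $a$ with $d(a)\le4r$. The vector $B=B(t,Y_t(a))=F(t,a)B_0(a)$ is bounded in $C^\rho([0,T])$, and $|B|\ge r$ by \eqref{lower}. By \eqref{alg},
\begin{equation}\label{Zk}
Z_k=\Omega_k\,J(n\otimes n)-JL_B(JP_k).
\end{equation}
Substituting this into \eqref{yde} gives a scalar equation for $\Omega_k(\cdot,a)$ of the form in Proposition \ref{ode}. Its forcing is bounded in $C^\rho$ by \eqref{tang}, and $|\Omega_k(0,a)|\le\|\Delta_k\omega_0^\pm\|_{L^\infty}\le C$. So $\Omega_k(\cdot,a)$ is bounded in $C^\rho$, and by \eqref{Zk} so is $Z_k(\cdot,a)$.
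\end{proof}

\begin{lem}\label{LL}
For $t\le T$,\quad $\|z^\pm(t)\|_{LL}\le C$.
\end{lem}

\begin{proof}
Since $z^\pm$ is bounded, it suffices to consider $0<|x-x'|\le r$. If $d(x)\ge2r$, the segment $[x,x']$ lies in $\{d\ge r\}$, and \eqref{reg2} applies. Otherwise the segment lies in $\{d\le3r\}\subset Y_t(\{d\le4r\})$, where $|\nabla v_k|\le C$. For every $m\ge1$, Lemma \ref{block} then gives
\[
|z^\pm(x)-z^\pm(x')|\le Cm|x-x'|+C2^{-(1-\gamma)m}.
\]
Choose $m$ with $2^{-(1-\gamma)m}$ comparable to $|x-x'|$.
\end{proof}

By \eqref{reg1}, and \eqref{lp} with $p=2$ and $p=16$, we have $M(T)\le2M(0)+CT^{5/8}\le3M_0$ for small $T_*$. This improves \eqref{boot}. The bounds \eqref{main} follow from Lemmas \ref{flow} and \ref{LL} and from \eqref{lp}. Theorem \ref{apriori} is proved.

\section{Proofs of Theorems 1.1, 1.2 and 1.3}

We begin with a form of Yudovich's energy argument \cite{Yu}. Let $z^\pm$ be a solution with $\|z^\pm(t)\|_{LL}\le L$, $L\ge1$. For $0<\epsilon\le1/2$, its mollification at scale $\epsilon$ satisfies
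\[
|\nabla z^\pm_\epsilon|+\epsilon^{-1}|z^\pm-z_\epsilon^\pm|\le CL\log(1/\epsilon).
\]
Let $\zeta=(\zeta^+,\zeta^-)\in H^1$ be divergence free. Integrating by parts in the term containing $z^\pm-z^\pm_\epsilon$, we find
\begin{equation}\label{tri}
\Big|\int(\zeta^\mp\cdot\nabla z^\pm)\cdot\zeta^\pm dx\Big|\le CL\log(1/\epsilon)\,\|\zeta\|_{L^2}\big(\|\zeta\|_{L^2}+\epsilon\|\nabla\zeta\|_{L^2}\big).
\end{equation}
Suppose that $\tilde z^\pm$ has the regularity of a solution and satisfies \eqref{sol} up to forces $f=(f^+,f^-)\in L^\infty(0,T;L^2)$. Suppose also that $\zeta^\pm=\tilde z^\pm-z^\pm$ is in $L^2$ initially. Then $\zeta\in W^{1,\infty}(0,T;L^2)\cap L^\infty(0,T;H^1)$ and
\[
\pl_t\zeta^\pm+\mathbb P(\tilde z^\mp\cdot\nabla\zeta^\pm+\zeta^\mp\cdot\nabla z^\pm)=f^\pm .
\]
The energy identity, \eqref{tri} and Gronwall's inequality give
\begin{equation}\label{stab}
\|\zeta(t)\|_{L^2}^2\le\epsilon^{-CLt}\Big(\|\zeta(0)\|_{L^2}^2+\sup_{\tau\le t}\big(\epsilon^2\|\nabla\zeta\|_{L^2}^2+\|f\|_{L^2}^2\big)\Big).
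\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1}]
The fields $u_0$ and $B_0-\bar B$ are log-Lipschitz and lie in $L^p$ for all $p>2$. Let $K=\{|B_0|\ge\delta\}$. Choose $r\le\min(1/10,\delta/6)$ so that $|B_0|\ge\delta/2$ within distance $5r$ of $K$. Put $d=\min(\mathrm{dist}(\cdot,K),1)-r$.

Let $\varphi\ge0$ be a mollifier supported in the unit disc, $\varphi_\epsilon=\epsilon^{-2}\varphi(\cdot/\epsilon)$, and
\[
z_0^{\pm,l}=\pm\bar B+(\varphi_{1/l}-\varphi_l)*(z_0^\pm\mp\bar B),\qquad l\ge1 .
\]
The multiplier vanishes at frequency zero and $\omega_0^\pm\in L^1$, so $z_0^{\pm,l}\mp\bar B\in H^\infty$. Also $z_0^{\pm,l}\to z_0^\pm$ uniformly. For $l>1/r$, the values of $\varphi_{1/l}*\omega_0^\pm$ on $\{d>0\}$ involve only points outside $K$, where \eqref{H} applies. The functions $\varphi_l*\omega_0^\pm$ are bounded in $C^1$. So \eqref{hyp} holds for large $l$, with $M_0$ independent of $l$.

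By Theorem \ref{apriori} and Proposition \ref{cont}, the smooth solutions $z^{\pm,l}$ exist up to $T=T_*$ and satisfy \eqref{main} uniformly. By \eqref{sol}, their time derivatives are bounded in $L^\infty(0,T;L^{16})$. A subsequence therefore converges locally uniformly on $[0,T]\times\R^2$, and the nonlinear terms converge weakly in $L^2$. The limit is a solution. The flows are uniformly Lipschitz in $(t,a)$. They converge to the flows of the limit fields, which are unique by Osgood's lemma. Hence \eqref{main} holds.

If $\tilde z^\pm$ is another solution with the same data, \eqref{stab} gives $\|\zeta(t)\|_{L^2}^2\le C'\epsilon^{2-CLt}$. Letting $\epsilon\to0$ shows that $\zeta=0$ for $t\le1/(CL)$. Iteration gives uniqueness on $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $w=u^{\mu,\nu}-u$, $h=B^{\mu,\nu}-B$ and $\zeta^\pm=w\pm h$. By Ladyzhenskaya's inequality, $\pl_t\zeta\in L^2(0,T;H^{-1})$. So the energy identity holds:
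\[
\frac12\frac d{dt}\|\zeta\|_{L^2}^2=-\sum_\pm\int(\zeta^\mp\cdot\nabla z^\pm)\cdot\zeta^\pm-2\mu\int\nabla u^{\mu,\nu}:\nabla w-2\nu\int\nabla B^{\mu,\nu}:\nabla h .
\]
The last two terms together are at most $-\frac\kappa2\|\nabla\zeta\|_{L^2}^2+C(\mu+\nu)$. By \eqref{tri} with $\epsilon=\kappa$, the first term is at most
\[
\tfrac\kappa2\|\nabla\zeta\|_{L^2}^2+C\big(\log(1/\kappa)+\kappa\log^2(1/\kappa)\big)\|\zeta\|_{L^2}^2 .
\]
Thus $\frac d{dt}\|\zeta\|_{L^2}^2\le C\log(1/\kappa)\|\zeta\|_{L^2}^2+C(\mu+\nu)$, and \eqref{rate} follows.
\end{proof}

Below, $\chi\in C_c^\infty(D(0,2))$ equals $1$ on $D(0,1)$, and $e_1,e_2$ is the standard basis.

\begin{proof}[Proof of Theorem \ref{thm3}(i)]
Let $\bar B=e_1$ and
\[
z_0^\pm=\pm e_1+\varepsilon\nabla^\perp\psi^\pm,\qquad \psi^+=\chi\,x_1x_2\log|x|,\qquad \psi^-=-\chi\,x_2^2/2 .
\]
Since $\triangle(x_1x_2\log|x|)=4x_1x_2/|x|^2$, \eqref{data} holds. Fix $\varepsilon>0$ so small that $|B_0|\ge1/2$. With $\delta=1/2$ we have $d\equiv-r$, so Lemma \ref{block} applies at every point. We work first with the approximations $z^{\pm,l}$ and omit the index $l$. Constants are independent of $l$, $m$ and $t$.

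The field $z_0^-$ is smooth uniformly in $l$. Lemma \ref{linear} with $E=E_{co}$ bounds $(\nabla z^-)\circ Y^+$ in $C^\rho([0,T];L^\infty)$. Both flows move points by $O(t)$. Hence
\[
\|\omega^-(t)\|_{L^\infty}\le C,\qquad \nabla z^-(t,Y_t^-(a))=\nabla z_0^-(a)+O(t^\rho).
\]
For the pieces $v_k$ of $z^+$, Lemma \ref{block} gives $Z_k(t,a)=\Delta_k\nabla z_0^+(a)+O(t^\rho)$. Integrate the equation for $\Omega_k$ and sum over $k\le m$, where $m\ge1$:
\begin{equation}\label{exp}
\sum_{k\le m}\Omega_k(t,a)=S_m\omega_0^+(a)-t\sk\big((S_m\nabla z_0^+)\nabla z_0^-\big)(a)+O(mt^{1+\rho}).
\end{equation}
For fixed $m$, the first two terms on the right converge uniformly, as $l\to\infty$, to those of the exact data. The first is bounded. On $D(0,1)$ the exact data have $\nabla z_0^-=\varepsilon e_1\otimes e_2$, so the second equals $-t\varepsilon^2S_m\pl_1\pl_2\psi^+$. Now $-\pl_1\pl_2\psi^+=\log_+(1/|x|)+O(1)$. By scaling,
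\[
-S_m\pl_1\pl_2\psi^+(a)=-\log(|a|+2^{-m})+O(1),\qquad |a|\le1 .
\]

Let $D_m=D(Y_t^-(0),2^{-m/2})$. Its preimage under $Y_t^-$ lies in $\{|a|\le C2^{-m/2}\}$, where the last expression is at least $m/3-C$. By Stokes' theorem and Lemma \ref{block}, the mean of $\curl\sum_{k>m}v_k$ over $D_m$ is $O(2^{m/2}2^{-7m/8})$. Using \eqref{exp} and then letting $l\to\infty$, we obtain for the exact solution and all large $m$
\[
\frac1{|D_m|}\int_{D_m}\omega^+(t)\,dx\ge mt\big(\varepsilon^2/3-Ct^\rho\big)-C .
\]
So $\omega^+(t)$ is unbounded for every small $t>0$, while $\omega^-(t)$ is bounded. Both $\omega=(\omega^++\omega^-)/2$ and $j=(\omega^+-\omega^-)/2$ are therefore unbounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}(ii)]
We take $\bar B=0$. The datum will be a sum of weak oscillating magnetic fields, each placed in a strongly straining Euler flow.

\emph{The Euler flow.} For large $N$, let $f$ be smooth and odd, with $0\le f\le1$ on $[0,\infty)$, $f=1$ on $[2^{-N},1]$, $f=0$ on $[2,\infty)$ and $\|f\|_{C^4}\le C2^{4N}$. Let $\hat u$ be the Euler solution with initial vorticity $f(x_1)f(x_2)$, with vorticity $\hat\omega$ and flow $\hat X_t$. Its $L^2$ and $LL$ norms are bounded independently of $N$. The standard estimates \cite[Chapter 3]{MB} give, for $t\le1$,
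\[
\|\nabla\hat u\|_{L^\infty}\le CN,\qquad \|\hat u\|_{H^5}+\|\nabla\hat X_t\|_{C^1}+\|\nabla\hat X_t^{-1}\|_{C^1}\le e^{CN}.
\]
The odd symmetries persist, so $\hat u_i=0$ on $\{x_i=0\}$, and $\hat\omega\ge0$ in the first quadrant. In particular $|\hat u_i|\le Cx_i\log(1/x_i)$ for $0<x_i\le1/2$. Following trajectories backwards, we get $\hat\omega(t)=1$ on $[2^{-N/2},1/2]^2$ for $t\le c$. The origin is fixed, $\nabla\hat u(t,0)$ is diagonal, and
\[
\pl_1\hat u_1(t,0)=\frac4\pi\int_{y_1,y_2>0}\frac{y_1y_2}{|y|^4}\,\hat\omega(t,y)\,dy\ge cN\qquad(t\le c).
\]
At time $t_N=N^{-1/2}$ we thus have $\nabla\hat X_{t_N}(0)=\mathrm{diag}(\Lambda,1/\Lambda)$, with $e^{c\sqrt N}\le\Lambda\le e^{CN}$.

\emph{The magnetic field.} Let $\sigma=e^{-N^2}$, $A_0=\sigma^2\chi\sin(x_2/\sigma)$ and $\hat B(t)=\nabla^\perp(A_0\circ\hat X_t^{-1})$. This field solves the induction equation with velocity $\hat u$. Direct computation gives $|\hat B_0|\le C\sigma$, $|\nabla\hat B_0|\le C$ and $|\hat B_0\cdot\nabla\hat B_0|\le C\sigma^2$. Since $(\hat B\cdot\nabla\hat B)\circ\hat X_t=(\hat B_0\cdot\nabla)^2\hat X_t$,
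\begin{equation}\label{err}
\|\nabla\hat B(t)\|_{L^2}\le e^{CN},\qquad \|\hat B\cdot\nabla\hat B(t)\|_{L^2}\le e^{CN}\sigma^2\qquad(t\le1).
\end{equation}
So $(\hat u,\hat B)$ solves \eqref{mhd} up to a force of size $e^{CN}\sigma^2$.

The second component of $\hat X_{t_N}^{-1}$ is $\Lambda x_2+O(e^{CN}|x|^2)$, with gradient $\Lambda e_2+O(e^{CN}|x|)$. Hence, uniformly for $|x|\le2\sigma^{2/3}$ as $N\to\infty$,
\[
\hat B(t_N,x)=-\sigma\Lambda\big(\cos(\Lambda x_2/\sigma)e_1+o(1)\big).
\]
With $h=\pi\sigma\Lambda^{-1}e_2$ it follows that
\begin{equation}\label{osc}
\|\hat B(t_N,\cdot+h)-\hat B(t_N)\|_{L^2(D(0,\sigma^{2/3}))}\ge c\Lambda\sigma^{5/3}.
\end{equation}

\emph{Superposition.} We define inductively
\[
(u_k,B_k)(t,x)=\lambda_k(\hat u,\hat B)\big(t,(x-x_k)/\lambda_k\big),\qquad N=N_k,\quad k\ge1,
\]
and write $\sigma_k,\Lambda_k,t_k$ for the corresponding parameters. This rescaling preserves \eqref{mhd}. Let $\mathcal U_k$ be the smooth solution of \eqref{mhd} with data $\sum_{i<k}(u_i,B_i)(0)$. Put $\sigma_0=1$ and $\lambda_k=2^{-k}\sigma_{k-1}$. Choose $N_k$, larger than its predecessors, so that $\mathcal U_k$ exists on $[0,t_k]$ and
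\[
\lambda_k^{-1}+\sup_{t\le t_k}\|\nabla\mathcal U_k\|_{L^2}\le N_k .
\]
Then choose $x_k$ so far away that the following hold:
\begin{itemize}
\item the initial vorticity and current of $(u_k,B_k)$ have supports disjoint from the earlier ones;
\item the cross terms between $\mathcal U_k$ and $(u_k,B_k)$ in \eqref{mhd} are at most $\sigma_k^2$ in $L^\infty(0,t_k;L^2)$;
\item $\|\mathcal U_k(t_k)\|_{L^2(D(x_k,1))}\le\sigma_k^2$.
\end{itemize}
This is possible because, before translation, both trajectories are compact in $H^3$. The datum $(u_0,B_0)=\sum_{k\ge1}(u_k,B_k)(0)$ satisfies \eqref{data}, and the terms of index greater than $k$ have total $L^2$ norm at most $C\sigma_k^2$.

Suppose that this datum has a solution $(u,B)$ on some $[0,T]$ with $LL$ norm at most $L$. For large $k$ we have $t_k\le T$. Compare $(u,B)$ with $\mathcal U_k+(u_k,B_k)$ by \eqref{stab}, with $\epsilon=\sigma_k^2$. By \eqref{err}, and because $t_k\to0$,
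\[
\|(u,B)(t_k)-\mathcal U_k(t_k)-(u_k,B_k)(t_k)\|_{L^2}\le e^{CN_k}\sigma_k^{2-CLt_k}\le\sigma_k^{7/4}
\]
for large $k$. Consider increments by the vector $\pi\lambda_k\sigma_k\Lambda_k^{-1}e_2$, measured in $L^2(D(x_k,\lambda_k\sigma_k^{2/3}))$. By \eqref{osc}, the increment of $B_k(t_k)$ is at least $c\lambda_k^2\Lambda_k\sigma_k^{5/3}$. By the $LL$ bound, the increment of $B(t_k)$ is at most $CL\lambda_k^2N_k^2\sigma_k^{5/3}$. The two differ by at most $4\sigma_k^{7/4}$. Since $\lambda_k^{-1}\le N_k$, we conclude that
\[
c\Lambda_k\le CLN_k^2+4N_k^2\sigma_k^{1/12}.
\]
For large $k$ this contradicts $\Lambda_k\ge e^{c\sqrt{N_k}}$.
\end{proof}

\end{document}
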